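\documentclass[12pt,oneside,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\E}{\mathbf{E}}
\renewcommand{\P}{\mathbf{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}^{n-1}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Rm}{\mathsf{R}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dotp}[1]{\langle #1\rangle}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

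\begin{document}

\title{Sharp classical simulation of quantum query algorithms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Given query access to $N$ bits, we ask how many classical queries are needed to reproduce the answer of a bounded-error quantum algorithm that makes $t$ queries. For $t=1$ we find the exact order, which is $\sqrt{N/\log N}$. This is also the randomized query complexity of the Forrelation problem, previously known to lie between $\sqrt N/\log N$ and $\sqrt N$. For every $t$, we show that the answer is $N^{1-\frac1{2t}}$ up to a polylogarithmic factor, as conjectured by Aaronson and Ambainis. Earlier lower bounds with this exponent required the advantage of the quantum algorithm to be exponentially small in $t$.

The algorithm behind the first result comes from higher-order debiasing in nonparametric statistics. It applies to every bounded quadratic polynomial.
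\end{abstract}
\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Quantum speedups in the query model}
Most provable quantum speedups live in the query model, where an algorithm pays only for its accesses to the input. Buhrman, Fortnow, Newman and R\"ohrig \cite{BFNR} asked how large such a speedup can be. To make the question quantitative, let $\Rm_t(N)$ be the largest randomized query complexity of a partial Boolean function of $N$ bits that can be computed with $t$ quantum queries and error at most $1/3$.

The central example is the \emph{Forrelation problem} \cite{Aar,AA}. Let $N=2n$, where $n$ is a power of two, and let $H$ be the orthogonal $n\times n$ Walsh--Hadamard matrix. For $x,y\in\{\pm1\}^n$, set
\begin{equation}\label{eq:forr}
\Phi(x,y)=\frac1n\dotp{y,Hx}.
\end{equation}
One must decide whether $\Phi\geq3/5$ or $|\Phi|\leq1/100$. A single quantum query produces a bit with mean $(1+\Phi)/2$. Aaronson and Ambainis \cite{AA} proved that $\Omega(\sqrt N/\log N)$ classical queries are needed, while $O(\sqrt N)$ suffice. They also conjectured that $t$ quantum queries can be worth $N^{1-\frac1{2t}}$ classical ones, up to logarithmic factors.

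The best general upper bound is due to Bravyi, Gosset, Grier and Schaeffer \cite{BGGS}, who proved that $\Rm_t(N)=O(tN^{1-\frac1{2t}})$. Bansal and Sinha \cite{BS} and Sherstov, Storozhenko and Wu \cite{SSW} obtained lower bounds with the same exponent, for $t$-query algorithms that succeed with probability $\frac12+2^{-\Theta(t)}$. Amplifying this probability to $2/3$ takes exponentially many repetitions, so their results give $\Rm_t(N)\geq N^{1-O(1/\log t)}$ for fixed $t$. Two questions remain.
\begin{enumerate}
\item Is $\sqrt N$ the true classical cost of one quantum query? In particular, what is the randomized query complexity of Forrelation?
\item Is the exponent $1-\frac1{2t}$ attained by quantum algorithms with bounded error?
\end{enumerate}
We settle both. The cost of one query is smaller than $\sqrt N$: the complexity of Forrelation and the quantity $\Rm_1(N)$ are both of order
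\[
\sqrt{N/\log N}.
\]
The second question has a positive answer: uniformly in $t$,
\[
\Rm_t(N)=N^{1-\frac1{2t}}(\log N)^{O(1)}.
\]

\subsection{Notation and computational context}
We write $[n]=\{1,\dots,n\}$, and $x^S=\prod_{i\in S}x_i$ for a set $S$ of coordinates. The diagonal matrix with diagonal $x$ is $D_x$. The symbol $\|\cdot\|$ denotes the Euclidean norm of a vector or the Hilbert--Schmidt norm of a tensor, and $\|\cdot\|_{\rm op}$ is the operator norm. Logarithms are natural and $\sign(0)=1$. Implicit constants are absolute, and $o(1)$ terms tend to zero with the dimension, uniformly in all other parameters.

A quantum query to $x\in\{\pm1\}^N$ applies $D_x$ to an index register, possibly under the control of a qubit. Operations that do not depend on $x$ are free. A randomized algorithm with $q$ queries is a distribution over decision trees of depth at most $q$. For a partial Boolean function $f$, we let $R(f)$ be the least number of queries of such an algorithm that computes $f$ with error at most $1/3$.

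We say that an algorithm \emph{estimates $p$ within $\eps$} if, on every input $x$, its output lies in $[p(x)-\eps,p(x)+\eps]$ with probability at least $2/3$. Following \cite{AABCD}, we let $c_t(N,\eps)$ be the least number of classical queries that suffices to estimate within $\eps$ the acceptance probability of any $t$-query quantum algorithm. Note that $\Rm_t(N)\leq c_t(N,1/7)$.

Only two facts about quantum algorithms are needed.
\begin{itemize}
\item[(Q1)] The acceptance probability of a $t$-query algorithm is a multilinear polynomial of degree at most $2t$ \cite{BBCMW}.
\item[(Q2)] If each of two real unit vectors $\alpha(x),\beta(x)$ can be prepared with $t$ queries, then some $t$-query algorithm accepts with probability $(1+\dotp{\alpha(x),\beta(x)})/2$ \cite{AA}. It prepares $(|0\rangle\alpha(x)+|1\rangle\beta(x))/\sqrt2$ and measures the first qubit in the Hadamard basis.
\end{itemize}

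\subsection{Optimal simulation of one query}
By (Q1), it is enough to estimate bounded polynomials of degree two.

\begin{theorem}[One query, upper bound]\label{thm:upper}
There is an absolute constant $C$ with the following property. Let $N\geq2$ and $N^{-1/8}\leq\eps\leq1$. Every polynomial $p:\{\pm1\}^N\to[-1,1]$ of degree at most two can be estimated within $\eps$ with at most
\[
\frac C\eps\sqrt{\frac N{\log N}}
\]
classical queries, made in two nonadaptive rounds.
\end{theorem}

Neither the dependence on $N$ nor the dependence on $\eps$ can be improved.

\begin{theorem}[One query, lower bound]\label{thm:lower1}
There is an absolute constant $c>0$ such that, for $N$ large enough, both $\Rm_1(N)$ and the randomized query complexity of Forrelation are at least $c\sqrt{N/\log N}$. Moreover, $c_1(N,\eps)\geq c\,\eps^{-1}\sqrt{N/\log N}$ for $N^{-1/8}\leq\eps\leq1/4$.
\end{theorem}

Since $\Phi$ is itself a quadratic polynomial bounded by $1$, we obtain the answer to the first question.

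\begin{corollary}
The randomized query complexity of Forrelation is $\Theta(\sqrt{N/\log N})$, and so is $\Rm_1(N)$. For $N^{-1/8}\leq\eps\leq1/4$, we have $c_1(N,\eps)=\Theta(\eps^{-1}\sqrt{N/\log N})$.
\end{corollary}

\begin{remark}
The main novelty here is the upper bound. A lower bound of order $\sqrt{N/\log N}$ was proved in \cite{BS} for the variant of Forrelation with thresholds $2^{-10}$ and $2^{-11}$. Theorem~\ref{thm:lower1} extends it to the original thresholds and to bounded error, by streamlining the martingale argument of \cite{AA}.
\end{remark}

\subsection{Optimal simulation of several queries}
Our second main result is a lower bound that holds for all $t$.

\begin{theorem}[Several queries, lower bound]\label{thm:lowert}
There is an absolute constant $N_0$ such that for all $N\geq N_0$ and $t\geq1$, some partial Boolean function $f$ of $N$ bits can be computed with $t$ quantum queries and error at most $1/8$, and satisfies
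\[
R(f)\geq\frac{N^{1-\frac1{2t}}}{(\log N)^{30}}.
\]
\end{theorem}

An estimate of the acceptance probability within $1/3$ determines $f$. The same bound therefore holds for $c_t(N,1/3)$, which is the conjecture of Aaronson and Ambainis in the form recorded in \cite{AABCD}. By \cite{BGGS} and the trivial bound $\Rm_t(N)\leq N$, the theorem is sharp up to a polylogarithmic factor for every $t$. As an example, for fixed $\gamma\in(0,1)$, a classical complexity of $N^{1-\gamma}$ is reached with $\lfloor1/(2\gamma)\rfloor+1$ bounded-error quantum queries, where \cite{BS,SSW} use $2^{O(1/\gamma)}$.

The function $f$ is built from random rotations and is not explicit. We do not prove the corresponding statement for $k$-fold Forrelation with Hadamard matrices, which was also conjectured in \cite{AA}.

\subsection{Higher-order debiasing}
Theorem~\ref{thm:upper} rests on a method from functional estimation \cite{BM,RLTV}, in the form given to it by Chaubet and Divol \cite{CD} for the eigenvalues of weighted Laplace operators. One part of the sample provides a pilot estimator. On the other part, each term of a Taylor expansion of the functional is estimated without bias by a $U$-statistic. The key idea of \cite{CD} is that mapping properties of the multilinear forms, such as operator norms, suffice to control the Hilbert--Schmidt norms in the Hoeffding decomposition. No formula for the forms is required. This suits our problem, because a norm bound is all that we know about an arbitrary quantum algorithm.

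Here is how the method enters. We want to estimate $\frac1n\dotp{y,v}$, where $v=Ux$ and $\|U\|_{\rm op}\leq1$. Reading a random fraction $\rho=q/n$ of $x$ gives a linear unbiased estimator $\hat v_j$ of each $v_j$, typically of size $\rho^{-1/2}$. We may then read $q$ bits of $y$, chosen with probabilities proportional to $|\hat v_j|$. The error of this second step is of order
\begin{equation}\label{eq:mass}
\frac1{\sqrt q}\cdot\frac1n\sum_j\E|\hat v_j|,
\end{equation}
that is, $\sqrt n/q$. This explains the bound $q=O(\sqrt n)$.

The quantity \eqref{eq:mass} involves only the first absolute moment of $\hat v_j$. To reduce that moment, we replace the linear target $v_j$ by the nonlinear functional
\[
\frac{e^{\theta v_j}-e^{-\theta v_j}}{2\theta},
\]
and debias it to all orders. The resulting estimators of $e^{\pm\theta v_j}$ can be made nonnegative. Their absolute moments then equal their means, which are close to $1$ for most $j$, so that $\E|\hat v_j|\approx1/\theta$. Taking $\theta=\sqrt{\rho\kappa}$ divides \eqref{eq:mass} by $\sqrt\kappa$. The price is a factor $e^{O(\kappa)}$ in the variance of $\frac1n\dotp{y,\hat v}$, which the operator norm of $U$ bounds by $e^{O(\kappa)}/q$. We can therefore take $\kappa$ to be a small multiple of $\log n$.

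\subsection{Related work}
The bound $O(N^{1-\frac1{2t}})$ was first stated in \cite{AA}. A gap in its proof was described in \cite{AABCD}, where the case $t=1$ was repaired. The general case was proved in \cite{BGGS} by sequential importance sampling, and our second round is a step of that kind. The reduction in Section~\ref{sec:quadratic} uses Grothendieck's inequality and variable splitting, and follows \cite{AA,AAIKS}. The product formula \eqref{eq:product} is known in Monte Carlo theory as the Poisson estimator \cite{Wag,BPRF}, where shifts are also used to make it nonnegative.

On the side of lower bounds, Tal \cite{Tal} replaced Hadamard matrices by random orthogonal matrices. He proposed to combine moment bounds for a hard distribution with bounds on the Fourier coefficients of decision trees, and the sharp form of the latter was obtained in \cite{SSW}. We follow this strategy and use the theorem of \cite{SSW}. The hard distributions in \cite{Tal,BS,SSW} are assembled from independent Gaussian pairs, and each pair costs a constant factor in the quantum advantage. We choose all blocks but the last uniformly, and round the final state. This natural distribution loses a constant factor only once. The difficulty, noted for such nonlinear distributions in \cite{AA}, is to analyze it. Our contribution is the moment bound of Proposition~\ref{prop:moments}.

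Girish and Servedio \cite{GS} and Canonne, Chen and Mestre \cite{CCM} study Forrelation under the extremal promise $\Phi=\pm1$, to which Theorem~\ref{thm:upper} also applies. Ye \cite{Ye} recently obtained a classical complexity of $N^{1-\gamma}$ with $2^{O(1/\gamma)}$ exact quantum queries. Finally, the conjecture treated here concerns all inputs. It is distinct from the conjecture of the same authors about simulation on most inputs, for which we refer to \cite{Tur}.

\subsection{Open questions}

\subsubsection*{The logarithm for several queries}
We do not know whether $\Rm_t(N)=o(N^{1-\frac1{2t}})$ for $t\geq2$. Our bias estimate uses the fact that $y$ has bounded coordinates. The intermediate states of a longer computation have no such property.

\subsubsection*{Explicit instances}
Can the random rotations in Theorem~\ref{thm:lowert} be replaced by Hadamard matrices, or by other efficient circuits?

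\subsubsection*{High accuracy}
We have not optimized the exponent $1/8$ in Theorem~\ref{thm:upper}, but our proof does not cover the whole range $\eps\gg N^{-1/2}$. Does the logarithmic gain persist there?

\subsection*{Organization}
Section~\ref{sec:bilinear} constructs the debiased estimator for bilinear forms of bounded operator norm. Section~\ref{sec:quadratic} deduces Theorem~\ref{thm:upper}. The two lower bounds are proved in Section~\ref{sec:lower}, and the facts about spherical harmonics that we need are in the Appendix.

\section{Estimation of bilinear forms}\label{sec:bilinear}

This section is devoted to the following statement.

\begin{proposition}\label{prop:bilinear}
Let $n$ be large enough, let $n^{-1/7}\leq\eps\leq1$, and let $U$ be a real $n\times n$ matrix with $\|U\|_{\rm op}\leq1$. Then $G=\frac1n\dotp{y,Ux}$ can be estimated within $\eps$ with $O(\eps^{-1}\sqrt{n/\log n})$ queries to $x,y\in\{\pm1\}^n$, made in two nonadaptive rounds.
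\end{proposition}

We fix the parameters
\begin{equation}\label{eq:param}
\kappa=10^{-8}\log n,\qquad q=\Big\lceil\frac{20}\eps\sqrt{\frac n\kappa}\Big\rceil,\qquad\rho=\frac qn,\qquad\theta=\sqrt{\rho\kappa},\qquad P=n^{1/300}.
\end{equation}
Thus $\theta$ is of order $\eps^{-1/2}(\kappa/n)^{1/4}$ and $\theta\sqrt q\geq20/\eps$. We take $n$ so large that $\kappa\geq1$ and $\theta\leq1$.

Let $v=Ux$, and let $u_j=(U_{ji}x_i)_{i\in[n]}$ be the $j$th row of $UD_x$. We have
\[
v_j=\sum_iu_{ji},\qquad\|u_j\|\leq1,\qquad\sum_jv_j^2\leq n.
\]
To take a \emph{Poisson sample of rate $\rho$} is to draw independent Poisson variables $K_1,\dots,K_n$ with mean $\rho$, and to query $x_i$ whenever $K_i\geq1$.

The variance analysis relies on an elementary bound for Hilbert--Schmidt norms in terms of operator norms. It plays the role of the variance control in \cite[Section~2]{CD}.

\begin{lemma}\label{lem:hs}
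Let $A$ be a matrix with rows $a_j$, let $z_j$ be vectors of norm at most $b$ in a Euclidean space, and let $c=(c_j)$ be a real vector. Then
\[
\Big\|\sum_jc_j\,a_j\otimes z_j\Big\|\leq b\,\|A\|_{\rm op}\|c\|.
\]
\end{lemma}
\begin{proof}
For each coordinate $r$ we have $\|\sum_jc_jz_{jr}a_j\|^2\leq\|A\|_{\rm op}^2\sum_jc_j^2z_{jr}^2$. Sum over $r$.
\end{proof}

\subsection{The pilot estimator}
A first sample is used to discard the coordinates at which $e^{\theta|v_j|}$ is too large.

\begin{lemma}\label{lem:pilot}
From independent Poisson samples of total rate $\rho$, one can compute a set $J\subset[n]$ such that, with probability at least $1-1/n$,
\begin{equation}\label{eq:pilot}
\frac1n\sum_{j\notin J}|v_j|\leq\theta\qquad\text{and}\qquad e^{\theta|v_j|}\leq P\quad\text{for all }j\in J.
\end{equation}
\end{lemma}
\begin{proof}
Let $r$ be an odd integer in $[16\log n,25\log n]$ and put $\lambda=2\sqrt{r/\rho}$. A Poisson sample of rate $\rho/r$ gives the estimator $\frac r\rho\sum_iK_iu_{ji}$, which has mean $v_j$ and variance at most $r/\rho$. Its error exceeds $\lambda$ with probability at most $1/4$. Let $\tilde v_j$ be the median over $r$ independent samples. By Hoeffding's inequality, $|\tilde v_j-v_j|>\lambda$ with probability at most $e^{-r/8}\leq n^{-2}$.

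Set $J=\{j:|\tilde v_j|\leq2\lambda\}$, and suppose that $|\tilde v_j-v_j|\leq\lambda$ for all $j$. If $j\notin J$, then $|v_j|>\lambda$ and so $|v_j|\leq v_j^2/\lambda$. This gives the first inequality, as $1/\lambda\leq\sqrt\rho\leq\theta$. If $j\in J$, then $\theta|v_j|\leq3\theta\lambda=6\sqrt{\kappa r}\leq0.003\log n$.
\end{proof}

From now on we condition on the pilot and assume that \eqref{eq:pilot} holds.

\subsection{Estimation of exponential functionals}
Take a new Poisson sample of rate $\rho$, and list its indices with multiplicity as $i_1,\dots,i_M$. For $w\in\R^n$, the $U$-statistic
\[
\mathbf U_m(w)=\rho^{-m}\sum_{a_1,\dots,a_m\in[M]\text{ distinct}}w_{i_{a_1}}\cdots w_{i_{a_m}}
\]
is unbiased for $(\sum_iw_i)^m$. Substituting it in the Taylor series of $\exp(\theta\sum_iw_i)$ gives
\begin{equation}\label{eq:product}
\cE(w)=\sum_{m\geq0}\frac{\theta^m}{m!}\mathbf U_m(w)=\prod_{i=1}^n\Big(1+\frac\theta\rho w_i\Big)^{K_i},
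\end{equation}
with $0^0=1$. Since $\E(1+a)^{K_i}=e^{\rho a}$ for all real $a$, and since $\theta^2/\rho=\kappa$,
\begin{equation}\label{eq:moments}
\E\,\cE(w)=e^{\theta\sum_iw_i},\qquad\E[\cE(w)\cE(w')]=e^{\theta\sum_i(w_i+w_i')}\,e^{\kappa\dotp{w,w'}}.
\end{equation}

The factors of $\cE(\pm u_j)$ may be negative at the large entries of $U$. We shift these entries, and only these, by known amounts. Define
\[
h_{ji}=|U_{ji}|\,\mathbf 1\{|U_{ji}|>\rho/\theta\},\qquad w_j(s)=h_j+su_j\quad\text{for }s\in[-1,1].
\]
Every coordinate of $w_j(s)$ is at least $-\rho/\theta$, so $\cE(w_j(s))\geq0$. As $h_{ji}\leq(\theta/\rho)U_{ji}^2$, all row sums and column sums of the matrix $(h_{ji})$ are at most $\theta/\rho$. By Schur's test, so is its operator norm. If $W(s)$ is the matrix with rows $w_j(s)$, we thus have
\begin{equation}\label{eq:W}
\|w_j(s)\|\leq2,\qquad\theta\|W(s)\|_{\rm op}\leq\theta+\theta^2/\rho\leq1+\kappa.
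\end{equation}
Finally, for $j\in J$, we set
\[
Z_j^\pm=e^{-\theta\sum_ih_{ji}}\,\cE(w_j(\pm1)),\qquad\hat v_j=\frac{Z_j^+-Z_j^-}{2\theta}.
\]
These quantities depend on $x$ only through the queried bits. Moreover $Z_j^\pm\geq0$ and $\E Z_j^\pm=e^{\pm\theta v_j}$.

\subsection{Bias, mass and variance}
Put
\[
\bar G=\frac1n\sum_{j\in J}y_j\hat v_j,\qquad\Lambda=\frac1n\sum_{j\in J}|\hat v_j|.
\]

\begin{lemma}\label{lem:control}
The following bounds hold.
\begin{enumerate}
\item \textbf{\emph{Bias.}} $|\E\bar G-G|\leq2\theta P$.
\item \textbf{\emph{Mass.}} $\E\Lambda\leq(1+\theta^2P)/\theta$.
\item \textbf{\emph{Variance.}} $\Var(\bar G)\leq P^2e^{18\kappa}/(n\theta^2)$.
\end{enumerate}
\end{lemma}
\begin{proof}
For real $a$, both $|\sinh a-a|$ and $\cosh a-1$ are at most $a^2e^{|a|}$. For $j\in J$, the nonnegativity of $Z_j^\pm$ and \eqref{eq:pilot} therefore give
\[
|\E\hat v_j-v_j|=\frac{|\sinh(\theta v_j)-\theta v_j|}\theta\leq\theta Pv_j^2,\qquad
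\E|\hat v_j|\leq\frac{\cosh(\theta v_j)}\theta\leq\frac{1+\theta^2Pv_j^2}\theta.
\]
We sum over $j\in J$ and use $\sum_jv_j^2\leq n$. By \eqref{eq:pilot}, the coordinates outside $J$ add at most $\theta$ to the bias. This proves (1) and (2).

For (3), let $\sigma,\tau$ be two signs. By \eqref{eq:moments},
\begin{align*}
\Cov(Z_j^\sigma,Z_l^\tau)&=e^{\theta(\sigma v_j+\tau v_l)}\big(e^{\kappa\dotp{w_j(\sigma),w_l(\tau)}}-1\big)\\
&=\sum_{m\geq1}\frac{\kappa^m}{m!}\big\langle e^{\sigma\theta v_j}w_j(\sigma)^{\otimes m},\,e^{\tau\theta v_l}w_l(\tau)^{\otimes m}\big\rangle.
\end{align*}
Summing over $j,l,\sigma,\tau$, we obtain the Hoeffding decomposition of the variance,
\begin{equation}\label{eq:hoeffding}
\Var(\bar G)=\frac1{4n^2\theta^2}\sum_{m\geq1}\frac{\kappa^m}{m!}\|F_m(1)-F_m(-1)\|^2,
\end{equation}
where $F_m(s)=\sum_{j\in J}y_je^{s\theta v_j}w_j(s)^{\otimes m}$. The derivative of this tensor is
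\begin{align*}
F_m'(s)={}&\sum_{j\in J}\theta v_jy_je^{s\theta v_j}\,w_j(s)^{\otimes m}\\
&+\sum_{a=1}^m\sum_{j\in J}y_je^{s\theta v_j}\,w_j(s)^{\otimes(a-1)}\otimes u_j\otimes w_j(s)^{\otimes(m-a)}.
\end{align*}
We apply Lemma~\ref{lem:hs} with $b=2^{m-1}$ to each sum over $j$. In the first line we take $A=W(s)$, and the coefficients have norm at most $\theta P\sqrt n$. In the second line we take $A=UD_x$, acting on the $a$th factor, and the coefficients have norm at most $P\sqrt n$. By \eqref{eq:W}, for $|s|\leq1$,
\[
\|F_m'(s)\|\leq2^{m-1}P\sqrt n\,(1+\kappa+m).
\]
Since $1+\kappa+m\leq(1+\kappa)(1+m)\leq e^\kappa2^m$, it follows that $\|F_m(1)-F_m(-1)\|\leq4^me^\kappa P\sqrt n$. Inserting this in \eqref{eq:hoeffding} proves (3).
\end{proof}

\subsection{The second round}
\begin{proof}[Proof of Proposition~\ref{prop:bilinear}]
The pilot and the sample defining $\hat v$ form the first round. If $\Lambda=0$, we output $\hat G=0$. Otherwise we draw $j_1,\dots,j_q\in J$ independently, with probabilities proportional to $|\hat v_j|$. We query the corresponding bits of $y$ and output
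\[
\hat G=\frac\Lambda q\sum_{a=1}^q\sign(\hat v_{j_a})\,y_{j_a}.
\]
Given the first round, $\hat G$ has mean $\bar G$ and variance at most $\Lambda^2/q$. Hence $\E|\hat G-\bar G|\leq\E\Lambda/\sqrt q$, and Lemma~\ref{lem:control} yields
\[
\E|\hat G-G|\leq2\theta P+\frac{Pe^{9\kappa}}{\theta\sqrt n}+\frac{1+\theta^2P}{\theta\sqrt q}.
\]
By \eqref{eq:param} and the assumption $\eps\geq n^{-1/7}$,
\[
\frac{\theta P}\eps=O\big(\kappa^{1/4}n^{\frac3{14}-\frac14+\frac1{300}}\big)=o(1),\qquad
\frac{Pe^{9\kappa}}{\eps\theta\sqrt n}=O\big(n^{\frac1{14}-\frac14+\frac1{100}}\big)=o(1).
\]
The last term is at most $(1+o(1))\eps/20$. For large $n$ we get $\E|\hat G-G|\leq\eps/10$, so the error exceeds $\eps$ with probability at most $1/10$.

We now remove the conditioning. The pilot fails with probability at most $1/n$. The first round has at most $2q$ queries on average, and we abort if it would have more than $20q$, which happens with probability at most $1/10$. The algorithm thus makes at most $21q$ queries and fails with probability at most $1/5+1/n\leq1/3$.
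\end{proof}

\section{Estimation of bounded quadratic polynomials}\label{sec:quadratic}

We use Grothendieck's inequality in its factorization form \cite[Section~2]{Pis}. If a real bilinear form $B$ on $\R^m$ satisfies $|B|\leq1$ on $[-1,1]^m\times[-1,1]^m$, then there are probability vectors $\alpha,\beta$ such that
\begin{equation}\label{eq:groth}
|B(x,y)|\leq2\Big(\sum_i\alpha_ix_i^2\Big)^{1/2}\Big(\sum_j\beta_jy_j^2\Big)^{1/2},\qquad x,y\in\R^m.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
For bounded $N$ we read the whole input, so we assume that $N$ is large. Write $p$ as a multilinear polynomial. Its constant term $p_0$ is its average on the cube, so $|p_0|\leq1$. Let $m=N+1$. There is a symmetric bilinear form $B$ on $\R^m$, with zero diagonal, such that $p(x)-p_0=B(z,z)$ for $z=(1,x)$.

The function $z\mapsto B(z,z)$ is even, hence bounded by $2$ on $\{\pm1\}^m$. Being multilinear, it is bounded by $2$ on $[-1,1]^m$. The identity
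\[
B(x,y)=B\big(\tfrac{x+y}2,\tfrac{x+y}2\big)-B\big(\tfrac{x-y}2,\tfrac{x-y}2\big)
\]
then shows that \eqref{eq:groth} applies to $B/4$.

Replace the variable $x_i$ by the average of $m_i=\lfloor m\alpha_i\rfloor+1$ new variables. There are at most $n=2m$ new variables, and we add unused ones to obtain a vector $x'\in\R^n$. By Jensen's inequality and the bound $\alpha_i/m_i\leq1/m$, we have $\sum_i\alpha_ix_i^2\leq\|x'\|^2/m$. Do the same for $y$, using $\beta$. The resulting form satisfies $|B'(x',y')|\leq\frac8m\|x'\|\|y'\|$, that is,
\[
B'(x',y')=\frac{16}n\dotp{y',Ux'}\qquad\text{with }\|U\|_{\rm op}\leq1.
\]
Give each new variable the value of the coordinate of $(1,x)$ from which it came. Then $B'(x',y')=p(x)-p_0$, and a query to $(x',y')$ costs at most one query to $x$. For large $N$ we have $\eps/16\geq n^{-1/7}$, and Proposition~\ref{prop:bilinear} with accuracy $\eps/16$ concludes the proof.
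\end{proof}

\section{Lower bounds}\label{sec:lower}

Both lower bounds come from a testing argument. If an algorithm with $q$ queries distinguishes two input distributions with a given advantage, then so does one of its decision trees. It is therefore enough to consider deterministic trees with values in $\{0,1\}$.

\subsection{Lower bound for one query}
Let $n\geq4$ be a power of two. For $\eta\in[-1,1]$, let $\P_\eta$ be the law of the centered Gaussian vector $Z=(X,Y)\in\R^{2n}$ such that $X$ and $Y$ are standard and $\E[YX^\top]=\eta H$. As in \cite{Aar,AA}, the input is $(x,y)=\sign(Z)$.

\begin{lemma}\label{lem:round}
We have $\E_\eta|\Phi-2\eta/\pi|=O(n^{-1/6})$.
\end{lemma}
\begin{proof}
Since $\E_\eta[x_iy_j]=\frac2\pi\arcsin(\eta H_{ji})$, the mean of $\Phi$ is $\frac2\pi\sqrt n\arcsin(\eta/\sqrt n)=2\eta/\pi+O(1/n)$. On $[-1,1]^{2n}$ we have
\[
|\Phi(x,y)-\Phi(x',y')|\leq n^{-1/2}(\|x-x'\|+\|y-y'\|).
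\]
Define $\Phi_\delta$ by replacing $\sign(a)$ with $\max(-1,\min(1,a/\delta))$. This changes a given coordinate with probability at most $\delta$, and by at most $1$. Hence $\E_\eta|\Phi-\Phi_\delta|\leq2\sqrt\delta$. As a function of $Z$, $\Phi_\delta$ is Lipschitz with constant $\sqrt2/(\delta\sqrt n)$, and the covariance of $Z$ has operator norm at most $2$. The Gaussian Poincar\'e inequality gives $\Var_\eta(\Phi_\delta)\leq4/(\delta^2n)$. Take $\delta=n^{-1/3}$.
\end{proof}

\begin{lemma}\label{lem:kl}
Every decision tree $F$ of depth $q$ satisfies
\[
|\E_\eta F-\E_0F|\leq3|\eta|q\sqrt{\frac{\log n}n}.
\]
\end{lemma}
\begin{proof}
We may assume that $0<|\eta|q\leq\sqrt n/2$, as the bound is otherwise trivial. We may also assume that $q\leq2n$ and that the tree always queries $q$ distinct coordinates $j_1,\dots,j_q$. Let $\cF_r$ be generated by the real values $Z_{j_1},\dots,Z_{j_r}$, so that $j_{r+1}$ is $\cF_r$-measurable. Given $\cF_r$, the law of $Z$ is the usual Gaussian conditional law given the coordinates in $S=\{j_1,\dots,j_r\}$. Let $M_r(j)$ and $V_r(j)$ be the conditional mean and variance of $Z_j$ under $\P_\eta$.

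The off-diagonal entries of the covariance matrix $\Sigma$ are at most $|\eta|/\sqrt n$ in absolute value. Hence $\|\Sigma_{SS}-I\|_{\rm op}\leq1/2$, and for $j\notin S$,
\begin{equation}\label{eq:condvar}
1-V_r(j)=\Sigma_{jS}\Sigma_{SS}^{-1}\Sigma_{Sj}\leq\sigma^2,\qquad\text{where }\sigma^2=\frac{2\eta^2q}n\leq\frac12.
\end{equation}

Fix $j$. Let $\tau_j$ be the number of queries made before $j$ is queried, with $\tau_j=q$ if it never is. This is a stopping time, and we put $\widetilde M_r(j)=M_{r\wedge\tau_j}(j)$. Given $\cF_{r-1}$, the increment $M_r(j)-M_{r-1}(j)$ is a centered Gaussian variable with variance $V_{r-1}(j)-V_r(j)$. By \eqref{eq:condvar}, these variances sum to at most $\sigma^2$ up to time $\tau_j$. The exponential martingale then gives $\E_\eta e^{a\widetilde M_r(j)}\leq e^{a^2\sigma^2/2}$ for all real $a$. Averaging over a centered Gaussian $a$ with variance $1/(2\sigma^2)$, we get $\E_\eta\exp(\widetilde M_r(j)^2/(4\sigma^2))\leq\sqrt2$. By Jensen's inequality,
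\begin{equation}\label{eq:max}
\E_\eta M_{r-1}(j_r)^2\leq\E_\eta\max_{j\in[2n]}\widetilde M_{r-1}(j)^2\leq4\sigma^2\log(3n).
\end{equation}

Under $\P_0$, the values $Z_{j_1},\dots,Z_{j_q}$ are independent and standard. By the chain rule, the Kullback--Leibler divergence of their law under $\P_\eta$ from their law under $\P_0$ is
\[
\frac12\sum_{r=1}^q\E_\eta\big[M_{r-1}(j_r)^2+V_{r-1}(j_r)-1-\log V_{r-1}(j_r)\big].
\]
We have $V-1-\log V\leq1-V$ for $V\in[1/2,1]$. By \eqref{eq:condvar} and \eqref{eq:max}, the divergence is at most $\frac12q\sigma^2(4\log(3n)+1)\leq9\eta^2q^2(\log n)/n$. Pinsker's inequality concludes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower1}]
Let $n$ be the largest power of two with $2n\leq N$, and ignore the remaining bits. As $2/\pi>3/5$, Lemma~\ref{lem:round} shows that an algorithm for Forrelation distinguishes $\P_1$ from $\P_0$ with advantage $1/3-o(1)$. By Lemma~\ref{lem:kl}, it makes $\Omega(\sqrt{n/\log n})$ queries.

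By (Q2) applied to $Hx/\sqrt n$ and $y/\sqrt n$, a one-query algorithm accepts with probability $(1+\Phi)/2$. It computes $\sign(\Phi)$ on the set $\{|\Phi|\geq3/5\}$ with error at most $1/5$. Comparing $\P_1$ with $\P_{-1}$ gives the bound on $\Rm_1(N)$.

Finally, let $N^{-1/8}\leq\eps\leq1/4$. Under $\P_{\pm4\eps}$, the acceptance probability equals $\frac12\pm\frac4\pi\eps+o(\eps)$ with probability $1-o(1)$. Since $4/\pi>1$, comparing an estimate within $\eps$ with $1/2$ distinguishes the two laws. Lemma~\ref{lem:kl} then gives $1/3-o(1)\leq24\eps q\sqrt{(\log n)/n}$.
\end{proof}

\begin{remark}
For a nonadaptive algorithm the index $j_r$ is fixed, and the bound \eqref{eq:max} improves to $\sigma^2$. Such algorithms need $\Omega(\sqrt N)$ queries for Forrelation. The second round in Theorem~\ref{thm:upper} is therefore necessary.
\end{remark}

\subsection{Lower bound for several queries}
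Let $n$ be large, put $L=\log n$, and let $k=2t$ satisfy $2\leq k\leq L$. The input is $x=(x^{(1)},\dots,x^{(k)})$, with blocks in $\{\pm1\}^n$. Given $U_1,\dots,U_k\in\SO(n)$, define
\[
\psi(x)=U_kD_{x^{(k-1)}}U_{k-1}\cdots D_{x^{(1)}}U_1e_1,\qquad\Psi(x)=\frac1{\sqrt n}\dotp{x^{(k)},\psi(x)}.
\]
This is a variant of Tal's rorrelation \cite{Tal}. It is the inner product of the unit vectors
\[
D_{x^{(t)}}U_t\cdots D_{x^{(1)}}U_1e_1\qquad\text{and}\qquad U_{t+1}^\top D_{x^{(t+1)}}\cdots U_k^\top D_{x^{(k)}}\frac{(1,\dots,1)^\top}{\sqrt n},
\]
each of which is prepared with $t$ queries. By (Q2), the partial function
\begin{equation}\label{eq:f}
f=\sign(\Psi)\quad\text{on the set }\{|\Psi|\geq3/4\}
\end{equation}
is computed with $t$ quantum queries and error at most $1/8$.

Let $\mu_\pm$ be the law under which $x^{(1)},\dots,x^{(k-1)}$ are independent and uniform, and $x^{(k)}=\pm\sign(\psi(x))$. Under $\mu_\pm$ we have $\Psi=\pm\|\psi\|_1/\sqrt n$. For $S\subset[kn]$, write $\hat\mu(S)=\E_{\mu_+}x^S$. The corresponding moment of $\mu_-$ has the same absolute value.

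\begin{proposition}\label{prop:moments}
Let $U_1,\dots,U_k$ be independent and Haar distributed. With probability $1-o(1)$, every set $S$ of size $\ell$ with $1\leq\ell\leq n/L^{27}$ satisfies
\[
|\hat\mu(S)|\leq3\Big(\frac{L^{24}\ell}n\Big)^{(1-\frac1k)\frac\ell2}.
\]
\end{proposition}

We first explain how this implies the theorem. We use the following result of \cite{SSW}: there is an absolute constant $C_0$ such that, for every decision tree $F:\{\pm1\}^m\to\{0,1\}$ of depth $q$ and every $\ell\geq1$, the Fourier coefficients of $F$ satisfy
\begin{equation}\label{eq:ssw}
\sum_{|S|=\ell}|\hat F(S)|\leq C_0^\ell\sqrt{\binom q\ell(1+\log m)^{\ell-1}}.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:lowert}]
Suppose first that $k=2t\leq\frac12\log N$, and let $n=\lfloor N/k\rfloor$. For large $N$ we have $n\geq N/\log N$ and $k\leq L$.

For fixed $x$ and Haar distributed rotations, $\psi(x)$ is uniform on the sphere. Writing it as a normalized Gaussian vector, we see from the law of large numbers that $\|\psi(x)\|_1/\sqrt n$ tends in probability to $\sqrt{2/\pi}>3/4$. By Markov's inequality, we can fix rotations for which the conclusion of Proposition~\ref{prop:moments} holds and $\mu_\pm(\pm\Psi\geq3/4)\geq0.99$. An algorithm that computes the function \eqref{eq:f} with error $1/3$ then distinguishes $\mu_+$ from $\mu_-$ with advantage at least $0.3$.

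Let $F$ be a decision tree of depth $q\leq n^{1-1/k}/L^{27}$. Its Fourier degree is at most $q$. By Proposition~\ref{prop:moments}, \eqref{eq:ssw} and the inequality $\binom q\ell\leq(eq/\ell)^\ell$, there is an absolute constant $C_1$ such that
\begin{align*}
|\E_{\mu_+}F-\E_{\mu_-}F|&\leq2\sum_{S\neq\emptyset}|\hat F(S)||\hat\mu(S)|
\leq6\sum_{\ell=1}^q\Big(\frac{C_1qL}\ell\Big)^{\frac\ell2}\Big(\frac{L^{24}\ell}n\Big)^{(1-\frac1k)\frac\ell2}\\
&\leq6\sum_{\ell\geq1}\Big(\frac{C_1L^{25}q}{n^{1-1/k}}\Big)^{\frac\ell2}=o(1).
\end{align*}
Thus $R(f)\geq n^{1-1/k}/L^{27}\geq N^{1-1/k}/(\log N)^{28}$.

If $2t>\frac12\log N$, we use the function constructed for $t_0=\lfloor\frac14\log N\rfloor\leq t$. For large $N$ we have $N^{1-1/(2t_0)}\geq e^{-3}N$, so the stated bound holds in this case too.
\end{proof}

It remains to bound the moments. We expand them along the eigenspaces of the Laplace operator on the sphere. Each component has a second moment that can be computed exactly, and hypercontractivity controls its tails.

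\begin{proof}[Proof of Proposition~\ref{prop:moments}]
We use the notation of Appendix~\ref{app:harmonics}. Write a nonempty set $S$ as $(S_1,\dots,S_k)$ according to the blocks, and put
\[
\ell=|S|,\qquad s=\max_{m\leq k}|S_m|,\qquad\sigma=\sum_{m<k}|S_m|.
\]
Then $1\leq s\leq\ell\leq\sigma+s$ and $\sigma\leq(k-1)s$.

\medskip\noindent\textbf{Decomposition in harmonics.}
For $g\in L^2(\Sph)$, define a function of the rotations by
\begin{align*}
\Gamma_S[g]&=\E_x\Big[g(\psi(x))\prod_{m<k}(x^{(m)})^{S_m}\Big]\\
&=\big(T_{U_1}\Pi_{S_1}T_{U_2}\cdots\Pi_{S_{k-1}}T_{U_k}g\big)(e_1),
\end{align*}
where $x$ is uniform. As $\psi(x)$ is uniform on the sphere for each $x$, Jensen's inequality shows that $\Gamma_S$ is a contraction from $L^2(\Sph)$ to $L^2(\SO(n)^k)$.

We have $\hat\mu(S)=\Gamma_S[g]$ for $g(z)=\prod_{i\in S_k}\sign(z_i)$. Decompose $g=\sum_{d\geq0}g_d$ with $g_d\in\cH_d$, so that $\sum_d\|g_d\|_2^2=1$. Since $g=\Pi_{S_k}g$ in $L^2$, each $g_d$ lies in $\Pi_{S_k}\cH_d$. Put $\Gamma_{S,d}=\Gamma_S[g_d]$.

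As a function of any one rotation, $\Gamma_{S,d}$ is a matrix coefficient of $\cH_d$. By Lemma~\ref{lem:hyper}, the functions $\Gamma_{S,d}$ for $d\geq0$ are orthogonal. To compute their norms, we first integrate over $U_1$, using that $U_1e_1$ is uniform. We then apply Lemma~\ref{lem:parity} to $U_2,\dots,U_k$ in turn. This gives
\begin{equation}\label{eq:second}
\E\,\Gamma_{S,d}^2=\|g_d\|_2^2\prod_{m<k}b_d(S_m).
\end{equation}
By Lemma~\ref{lem:parity}, $\Gamma_{S,d}=0$ when $d<s$. For $d\geq s$, the same lemma gives
\begin{equation}\label{eq:l2}
\|\Gamma_{S,d}\|_2\leq\Big(\frac dn\Big)^{\gamma_d},\qquad\text{where }\gamma_d=\frac{(k-1)d+\sigma}4.
\end{equation}
We split the sum over $d$ at $d_\star=\lfloor n/L^{25}\rfloor$.

\medskip\noindent\textbf{The low degrees.}
Let $1\leq d\leq d_\star$. Lemma~\ref{lem:hyper} with $p=1+L$ and Markov's inequality give
\[
\P\big(|\Gamma_{S,d}|>e^{3kd}L^{2kd}\|\Gamma_{S,d}\|_2\big)\leq e^{-3kdp}\leq n^{-3kd}.
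\]
At most $(n+1)^{kd}\leq n^{2kd}$ sets $S$ satisfy $s\leq d$, and $\sum_{d\geq1}n^{-kd}=o(1)$. For large $n$ we have $e^{3kd}L^{2kd}\leq L^{3kd}\leq L^{24\gamma_d}$, because $3k\leq6(k-1)$. Put $a=L^{24}/n$. By \eqref{eq:l2} and a union bound, with probability $1-o(1)$,
\[
|\Gamma_{S,d}|\leq(ad)^{\gamma_d}\qquad\text{for all }S\neq\emptyset\text{ and }s\leq d\leq d_\star.
\]

These bounds decrease geometrically in $d$. Indeed, $\gamma_s\leq(k-1)s/2$ implies that $(d/s)^{\gamma_s}\leq e^{(k-1)(d-s)/2}$. Since $e^2ad_\star\leq e^2/L\leq1/16$, we get
\[
(ad)^{\gamma_d}\leq(as)^{\gamma_s}(e^2ad_\star)^{(k-1)(d-s)/4}\leq2^{-(d-s)}(as)^{\gamma_s}.
\]
The leading exponent satisfies
\[
\gamma_s-\Big(1-\frac1k\Big)\frac\ell2\geq\gamma_s-\frac{k-1}{2k}(\sigma+s)=\frac{k-2}{4k}\big((k-1)s-\sigma\big)\geq0.
\]
For $\ell\leq n/L^{27}$ we have $as\leq a\ell\leq1$, and we conclude that
\begin{equation}\label{eq:low}
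\sum_{d\leq d_\star}|\Gamma_{S,d}|\leq2(as)^{\gamma_s}\leq2(a\ell)^{(1-\frac1k)\frac\ell2}.
\end{equation}

\medskip\noindent\textbf{The high degrees.}
Let $\Gamma_S^\star=\hat\mu(S)-\sum_{d\leq d_\star}\Gamma_{S,d}$. By orthogonality, \eqref{eq:second} and Lemma~\ref{lem:parity},
\[
\E(\Gamma_S^\star)^2\leq\sup_{d>d_\star}b_d(S_1)\leq(d_\star/n)^{d_\star/2}\leq e^{-4d_\star}.
\]
Hence $|\Gamma_S^\star|>e^{-d_\star}$ with probability at most $e^{-2d_\star}$. The number of sets of size at most $n/L^{27}$ is at most $(kn+1)^{n/L^{27}}\leq e^{2n/L^{26}}\leq e^{d_\star}$. With probability $1-o(1)$, all nonempty sets of such size therefore satisfy
\[
|\Gamma_S^\star|\leq e^{-d_\star}\leq n^{-\ell}\leq(a\ell)^{(1-\frac1k)\frac\ell2}.
\]
Adding this to \eqref{eq:low} completes the proof.
\end{proof}

\appendix

\section{Spherical harmonics}\label{app:harmonics}

Let $n\geq3$. The sphere and the group $\SO(n)$ carry their invariant probability measures. Let $\mathcal P_d$ be the space of real homogeneous polynomials of degree $d$ in $n$ variables, and let $\cH_d\subset\mathcal P_d$ consist of the harmonic ones. We use the following classical facts \cite[Chapter~1]{DX}.
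\begin{itemize}
\item We have $\mathcal P_d=\cH_d\oplus\|z\|^2\mathcal P_{d-2}$, and $L^2(\Sph)$ is the orthogonal sum of the spaces $\cH_d$.
\item The spherical Laplace operator acts on $\cH_d$ as multiplication by $-d(d+n-2)$.
\item The space $\cH_d$ is irreducible under the operators $T_Ug(z)=g(Uz)$, for $U\in\SO(n)$.
\end{itemize}

\subsection{Parity projections}
For $A\subset[n]$, define $\Pi_Ag(z)=\E_x[x^Ag(D_xz)]$, with $x$ uniform in $\{\pm1\}^n$. This is the orthogonal projection onto the functions that are odd in the coordinates of $A$ and even in the others. It preserves each $\cH_d$. Set
\[
b_d(A)=\frac{\dim\Pi_A\cH_d}{\dim\cH_d}\in[0,1].
\]

\begin{lemma}\label{lem:parity}
If $g\in\cH_d$ and $U$ is Haar distributed, then $\E\|\Pi_AT_Ug\|_2^2=b_d(A)\|g\|_2^2$. Moreover, $b_d(A)=0$ for $d<|A|$, and
\[
b_d(A)\leq\Big(\frac dn\Big)^{\frac{d+|A|}2}\quad\text{for }d\geq1,\qquad
b_d(A)\leq\Big(\frac{d_\star}n\Big)^{\frac{d_\star}2}\quad\text{for }d\geq d_\star\geq2.
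\]
\end{lemma}
\begin{proof}
The symmetric operator $\E[T_Ug\otimes T_Ug]$ on $\cH_d$ commutes with all rotations. Its eigenspaces are invariant, so it is a multiple of the identity. Its trace is $\|g\|_2^2$, which gives the first claim.

The monomials in $\Pi_A\mathcal P_d$ are the products of $z^A$ with a monomial of degree $j=(d-|A|)/2$ in $z_1^2,\dots,z_n^2$. There are none unless $j$ is a nonnegative integer. In that case, the decomposition of $\mathcal P_d$ gives
\[
\dim\Pi_A\cH_d=\binom{n-1+j}j-\binom{n-2+j}{j-1}=\binom{n-2+j}j.
\]
Also $\dim\cH_d\geq\dim\mathcal P_d-\dim\mathcal P_{d-1}=\binom{n-2+d}d$. Therefore
\[
b_d(A)\leq\prod_{i=j+1}^d\frac i{n-2+i}\leq\Big(\frac d{n-2+d}\Big)^{\frac{d+|A|}2}.
\]
This proves the first inequality for $d\geq2$. For $d=1$, the only nonzero value is $b_1(A)=1/n$, taken when $|A|=1$. The second inequality follows because $(1+\frac{n-2}d)^d$ increases with $d$.
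\end{proof}

\subsection{Hypercontractivity}
A \emph{matrix coefficient of $\cH_d$} is a function $U\mapsto\varphi(T_Ug)$, where $g\in\cH_d$ and $\varphi$ is a linear form on $\cH_d$.

\begin{lemma}\label{lem:hyper}
Let $\Gamma$ be a smooth function on $\SO(n)^k$ that is a matrix coefficient of $\cH_d$ in each variable. If $d\leq n-2$ and $p\geq2$, then
\[
\|\Gamma\|_p\leq(p-1)^{2kd}\|\Gamma\|_2.
\]
For arbitrary degrees, two such functions with different values of $d$ are orthogonal.
\end{lemma}
\begin{proof}
Give $\SO(n)$ the metric induced by the Hilbert--Schmidt norm. The matrices $(e_ie_j^\top-e_je_i^\top)/\sqrt2$, for $i<j$, form an orthonormal basis of its Lie algebra. The spherical Laplace operator is $\sum_{i<j}(z_i\partial_j-z_j\partial_i)^2$. It follows that a matrix coefficient of $\cH_d$ is an eigenfunction of $-\Delta_{\SO(n)}$ with eigenvalue $d(d+n-2)/2$. On the product group, we thus have $-\Delta\Gamma=\lambda\Gamma$ with $\lambda=kd(d+n-2)/2$. Different degrees give different eigenvalues, whence the orthogonality.

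The Ricci curvature of $\SO(n)$, and hence of $\SO(n)^k$, equals $r_0=(n-2)/4$ \cite[Chapter~5]{Mec}. On a compact connected manifold with Ricci curvature at least $r_0>0$, the theorems of Bakry--\'Emery and Gross give $\|e^{\tau\Delta}\Gamma\|_p\leq\|\Gamma\|_2$ when $e^{2r_0\tau}=p-1$ \cite[Chapter~5]{BGL}. Therefore $\|\Gamma\|_p\leq(p-1)^{\lambda/(2r_0)}\|\Gamma\|_2$. Finally, $\lambda/(2r_0)=kd(d+n-2)/(n-2)\leq2kd$.
\end{proof}

\end{document}
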